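\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{theoremu}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{claimu}{Claim}

\newcommand{\ca}[1]{\mathcal{#1}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kb}{\bar{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Spec}{Spec}
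\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}

\title{The homotopy exact sequence for isocrystals along proper morphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the homotopy sequence of overconvergent fundamental groups is exact for every proper flat morphism with geometrically reduced and connected fibres, over an arbitrary connected variety in characteristic $p$. These are the hypotheses of Grothendieck's theorem for the \'etale fundamental group; Lazda and P\'al had treated smooth projective morphisms over a smooth base. The proof applies equally to convergent isocrystals. For smooth proper morphisms of smooth varieties it also gives the homotopy exact sequence for the crystalline fundamental group, solving a problem of Di Proietto, Tonini and Zhang. For flat proper morphisms of normal varieties, where multiple fibres may occur, we show that exactness holds \'etale locally on the base if and only if it does for the \'etale fundamental group.
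\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

A fibration of topological spaces with connected base and fibre gives rise to an exact sequence of fundamental groups. One of the first things to ask of a fundamental group in algebraic geometry is therefore for which morphisms $f:X\to S$ the sequence
\[ \pi_1(X_s)\to\pi_1(X)\to\pi_1(S)\to 1 \]
is exact. For the \'etale fundamental group the standard answer is Grothendieck's: it suffices that $f$ be proper and flat, with geometrically reduced and geometrically connected fibres \cite[X.1.4]{SGA1}. Both the base and the fibres may be singular. For normal schemes the condition on the fibres can be weakened, see \cite{Nag}.

Fundamental groups defined by Tannakian duality have required stronger hypotheses. Zhang \cite{Zha14} and dos Santos \cite{dS15} treated integrable connections and stratified bundles along smooth morphisms of smooth varieties. For $p$-adic coefficients in characteristic $p$, the closest earlier result is the theorem of Lazda and P\'al \cite{LP}: the sequence of overconvergent fundamental groups is exact if $f$ is smooth and projective and $S$ is smooth. For the crystalline fundamental group, Di Proietto, Tonini and Zhang proved a K\"unneth formula, and recorded the homotopy sequence as an open problem \cite[Introduction]{DTZ}.

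We show here that Grothendieck's theorem holds for isocrystals with its original hypotheses. No Frobenius structures are assumed.

\begin{theoremu}[\ref{theo: main}]
Let $f:X\to S$ be a proper flat morphism of varieties over a perfect field $k$ of characteristic $p>0$, with geometrically reduced and geometrically connected fibres. Suppose that $S$ is connected, and let $x\in X(k)$ and $s=f(x)$. Then the sequence
\[ \pi_1^\dagger(X_s,x)\to\pi_1^\dagger(X,x)\to\pi_1^\dagger(S,s)\to 1 \]
of overconvergent fundamental groups is exact. The same is true for convergent fundamental groups.
\end{theoremu}

\begin{theoremu}[\ref{theo: crys}]
If moreover $f$ and $S$ are smooth, then the sequence of crystalline fundamental groups is exact.
\end{theoremu}

Reducedness of the fibres cannot be dropped from the first theorem (Example \ref{exa: multiple}). For normal varieties we can say exactly what replaces it, at least locally on the base.

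\begin{theoremu}[\ref{theo: etale}]
Suppose that $k$ is algebraically closed. Let $f:X\to S$ be a proper morphism of connected normal varieties, with connected fibres. Assume that every closed fibre has a component of dimension $\dim X-\dim S$, for example that $f$ is flat. Then the overconvergent (or convergent) homotopy sequence is exact after every \'etale base change if and only if the \'etale one is.
\end{theoremu}

We do not prove this last equivalence for arbitrary proper morphisms. Without the hypothesis on dimensions it would imply de Jong's conjecture on convergent isocrystals over simply connected varieties (Remark \ref{rem: dJ}).

The hard part of these statements is that the image of $\pi_1(X_s)$ is normal. Lazda and P\'al reduce to families of curves, lift these to characteristic $0$, and apply an analytic version of dos Santos' theory of stratified schemes. Their reductions use repeatedly that a dense open immersion induces a surjection on fundamental groups. Langer and Zhang have extended this surjectivity to geometrically unibranch varieties, but it fails for nodal curves, and for convergent and crystalline fundamental groups it fails even on smooth varieties \cite{LZa,LZb}.

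We take from \cite{LP} the idea of passing to liftable families of curves. However, we never discard a fibre, we use only linear objects, and we do not rely on the main theorems of \cite{LP} or \cite{dS15}. Normality amounts to saying that the linear spans of the monodromy groups of an isocrystal $E$ on the fibres of $f$ form a sub-isocrystal of $\ca{E}nd(E)$. This is a case of a more general statement: the sub-objects generated on the various fibres by a sub-object given along a section fit together (Theorem \ref{theo: gen}). For a projective family of curves over a smooth affinoid, such a statement follows from a short argument with formal solutions (\S\ref{sec: analytic}). Since nodal curves lift, we can then carry a sub-object from one section of $f$ to any other, after altering the base and possibly increasing the rank (\S\ref{sec: transport}). We do this until the rank is maximal. The result is a sub-object on a proper cover of $X$, and reducedness of the fibres is what makes it descend (\S\ref{sec: gen}). The descent theorems of Ogus \cite{Ogu84} and Lazda \cite{Laz22} are used throughout; in the crystalline case we prove a substitute for sub-objects in \S\ref{sec: descent}.

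On the way we show that for any proper morphism with geometrically connected fibres, a convergent or overconvergent isocrystal which is trivial on the fibres comes from the base (Theorem \ref{theo: trivial}). In \S\ref{sec: app} we deduce constancy of monodromy in families, and K\"unneth and Lefschetz theorems for singular varieties.

\subsection*{Notations and conventions}

\begin{itemize}
\item The field $k$ is perfect of characteristic $p>0$, with algebraic closure $\kb$. It is the residue field of a complete discrete valuation ring $\ca{V}$, with uniformiser $\varpi$ and fraction field $K$ of characteristic $0$. For a finite extension $k'\subset\kb$ of $k$ we write $\ca{V}'$ and $K'$ for the corresponding unramified extensions. The union of the $K'$ is $K^\nr$, and $\bar K$ is its algebraic closure.
\item Varieties are separated $k$-schemes of finite type, and connected spaces are non-empty. An alteration is a proper, surjective, generically finite morphism of integral varieties. By \cite[Theorem 4.1]{dJ96}, every integral variety has a generically \'etale alteration which is the complement of a divisor in a smooth projective variety.
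\item Formal schemes are flat, separated and of finite type over $\ca{V}$.
\item A \emph{connection} on a rigid space is a vector bundle with an integrable connection relative to $K$. A \emph{sub-connection} is a sub-bundle stable under the connection. On a smooth space, every stable coherent subsheaf is a sub-connection.
\item A homomorphism of affine group schemes is called surjective if it is faithfully flat.
\end{itemize}

\section{The homotopy sequence for proper morphisms}\label{sec: setup}

We treat three categories together. For $\star=\dagger$, $\conv$ or $\crys$, let $\I(X)$ be the category of overconvergent isocrystals on $X/K$, of convergent isocrystals on $X/K$, or of finitely presented crystals on $X/\ca{V}$ up to isogeny. When $\star=\crys$ we make the following standing assumptions: $\ca{V}=W(k)$ and $\varpi=p$, every variety on which we consider isocrystals is smooth, and the morphism called $f$ is smooth. All the constructions below respect these.

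We use the following standard properties.

\begin{enumerate}
\item[(I1)] The category $\I(X)$ is a rigid abelian $K$-linear tensor category. Its objects have locally constant rank, and pull-backs are exact and preserve the rank. Hence if $X$ is connected, equalities of morphisms and inclusions between sub-objects can be tested at a single closed point. If moreover $x\in X(k)$, then $x^*$ makes $\I(X)$ neutral Tannakian, and we write $\pi_1^\star(X,x)$ for its Tannaka dual. See \cite[\S2.3]{Ber96}, \cite[\S1]{LZb} and \cite[\S1]{DTZ}.

\item[(I2)] Let $\fr{T}$ be a formal scheme, not necessarily smooth, and let $T\subset\fr{T}_k$ be open, with $T=\fr{T}_k$ unless $\star=\dagger$. Given a morphism $T\to X$, every $M\in\I(X)$ has a \emph{realisation} on $\fr{T}$. This is a connection on a strict neighbourhood of $]T[$ in $\fr{T}_K$, thus on all of $\fr{T}_K$ if $T=\fr{T}_k$. Realisation is an exact tensor functor, compatible with pull-back in $X$ and in $(T,\fr{T})$. See \cite[Chapters 7, 8]{LS07}; for $\star=\crys$, evaluate the crystal on the thickenings $\fr{T}\otimes\mathbb{Z}/p^n$.

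\item[(I3)] Let $X$ be smooth. If $\star=\dagger$, suppose that $X$ is open in a smooth proper variety $\bar X$; otherwise put $\bar X=X$. Cover $\bar X$ by opens $\bar X_i$ with smooth formal lifts $\fr{X}_i$. Then a sub-connection of the realisation of $M$ on $\fr{X}_i$ defines a sub-object of the restriction of $M$ to the pair $(X\cap\bar X_i,\bar X_i)$. These glue to a sub-object of $M$ if they agree on overlaps, which can be tested at points as in (I1). See \cite[Proposition 2.2.7, \S2.3]{Ber96}; for $\star=\crys$, intersect with a $p$-torsion-free lattice in $M$.

\item[(I4)] For $\star=\dagger,\conv$, proper surjections are morphisms of effective descent for $\I$, by \cite[Theorem 5.1]{Laz22} and \cite[Theorem 4.6]{Ogu84}. As Zariski descent also holds, the same is true of all h-covers, and in particular of \'etale surjections.
\end{enumerate}

Let $f:X\to S$ be a proper morphism with geometrically connected fibres and connected base. For $x\in X(k)$ and $s=f(x)$, the \emph{homotopy sequence at $x$} is the complex of affine $K$-group schemes
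\[ \pi_1^\star(X_s,x)\to\pi_1^\star(X,x)\to\pi_1^\star(S,s)\to 1. \]

\begin{theorem}\label{theo: main}
Let $\star=\dagger$ or $\conv$. If $f$ is flat with geometrically reduced fibres, then the homotopy sequence is exact at every $x\in X(k)$.
\end{theorem}

\begin{theorem}\label{theo: crys}
Let $\star=\crys$. If $f$ and $S$ are smooth, then the homotopy sequence is exact at every $x\in X(k)$.
\end{theorem}

The proofs will be completed in \S\ref{sec: gen}. They involve all geometric points, for which we fix some notation. If $x\in X(\kb)$ is defined over $k'$, we put $M_x=x^*M\otimes_{K'}K^\nr$. For $s\in S(\kb)$, an isocrystal on the geometric fibre $X_s$ will mean an object of the $2$-colimit over $k'$ of the categories $\I(X\times_S\Spec k')$. This colimit is Tannakian over $K^\nr$, with a fibre functor at each point of $X_s(\kb)$.

Finally, let $\fr{B}$ be a smooth formal scheme and $b\in\fr{B}(k')$. Choose a $\ca{V}'$-point lifting $b$, and \'etale co-ordinates $t_1,\dots,t_d$ centred at it. We call
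\[ \fr{D}=\Spf\ca{V}'\gen{t_1/\varpi,\dots,t_d/\varpi}\to\fr{B}, \]
or its generic fibre $D$, a \emph{standard polydisc} at $b$. The map $D\to\fr{B}_K$ is flat. The special fibre of $\fr{D}$ maps to the point $b$, so by (I2) the realisation of an isocrystal $M$ becomes the trivial connection $b^*M\otimes\ca{O}_D$ on $D$.

\section{Descent for sub-objects}\label{sec: descent}

Sub-objects are determined by their fibres, and it will be convenient to write down the fibres first.

\begin{definition}
A \emph{family of subspaces} of $M\in\I(X)$ is a collection $F$ of $K^\nr$-subspaces $F_x\subset M_x$, one for each $x\in X(\kb)$. It is \emph{effective} if it is the collection of fibres of a sub-object of $M$. For $g:Y\to X$ we define $g^*F$ by $(g^*F)_y=F_{g(y)}$.
\end{definition}

\begin{proposition}\label{prop: descent}
Let $g:Y\to X$ be a proper surjection or, if $\star\neq\crys$, an \'etale surjection. If $g^*F$ is effective, then so is $F$.
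\end{proposition}

\begin{proof}[Proof for $\star=\dagger,\conv$]
Let $F'\subset g^*M$ be the sub-object with fibres $g^*F$. Its two pull-backs to $Y\times_XY$ have the same fibres, so they are equal. Thus $F'$ descends by (I4).
\end{proof}

In the crystalline case we first need a purity statement.

\begin{lemma}\label{lemma: purity}
Let $\star=\crys$, and let $U\subset X$ be an open subset whose complement has codimension at least $2$. For $M\in\I(X)$, every sub-object of $M|_U$ extends to a sub-object of $M$.
\end{lemma}

\begin{proof}
Extensions are unique, so we may assume that $X$ is affine and connected, with a smooth lift $\fr{X}=\Spf A$ admitting \'etale co-ordinates. Let $\partial_j$ be the dual derivations, and $\fr{U}\subset\fr{X}$ the open formal subscheme on $U$. By induction on $n$ we have $H^0(U,\ca{O}_{\fr{X}}/p^n)=A/p^n$. It follows that $H^0(\fr{U},\ca{O})=A$, and that
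\[ \mathsf{H}:=H^1(\fr{U},\ca{O})=\varprojlim\nolimits_n H^1(U,\ca{O}_{\fr{X}}/p^n) \]
is $p$-adically separated and $p$-torsion-free, with $\mathsf{H}/p\subset H^1(U,\ca{O}_U)$.

We claim that a class $c\in\mathsf{H}$ killed by all the $\partial_j$ is zero. If not, then after dividing by a power of $p$ its reduction $\bar c$ is non-zero. Since $\mathsf{H}$ is torsion-free, $c$ is killed by all the operators $\partial^{I}/I!$ with $I\neq0$. By the Leibniz rule, the annihilator of $\bar c$ in $\ca{O}(X)$ is stable under these operators. It is non-zero, because $H^1(U,\ca{O}_U)$ is supported on $X\setminus U$. A non-zero function has a non-zero Taylor coefficient at every point, so the annihilator is the unit ideal, which is absurd.

Now let $\ca{M}$ be the realisation of $M$, and $\ca{F}\subset\ca{M}|_{\fr{U}_K}$ a sub-connection of rank $r$. As $\fr{U}$ is regular, $\det\ca{F}$ extends to a line bundle on $\fr{U}$. The reduction of this line bundle extends to $X$, so after localising on $X$ we may suppose it trivial. Then $\det\ca{F}$ is given, on a finite affine cover of $\fr{U}$, by a cocycle $u_{\alpha\beta}\in1+p\ca{O}$. The logarithm identifies $1+2p\ca{O}$ with $2p\ca{O}$; let $c\in\mathsf{H}$ be the class of $(2p)^{-1}\log u_{\alpha\beta}^2$. The connection on $\det\ca{F}$ expresses a $p$-power multiple of $d\log u_{\alpha\beta}$ as a coboundary. Hence $\partial_jc=0$ for all $j$, and so $c=0$.

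Thus $(\det\ca{F})^{\otimes2}$ has a nowhere vanishing section $v$ on $\fr{U}_K$. Since $\ca{M}$ is projective and $H^0(\fr{U}_K,\ca{O})=A_K$, it extends to a section of $(\bigwedge^r\ca{M})^{\otimes2}$ on $\fr{X}_K$. The kernel of
\[ \ca{M}\to\textstyle\bigwedge^{r+1}\ca{M}\otimes\bigwedge^r\ca{M},\qquad m\mapsto m\wedge v \]
is a saturated coherent subsheaf extending $\ca{F}$. It is stable under the connection because it is so on $\fr{U}_K$, and we conclude by (I3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: descent} for $\star=\crys$]
We may assume that $X$ is connected, and we may replace $Y$ by any smooth proper $Y$-variety surjecting onto $X$. Choose a closed subvariety $Y_1\subset Y$ which is an alteration of $X$. Let $\mathbb{E}$ be the separable closure of $k(X)$ in $k(Y_1)$, and $q$ a power of $p$ with $k(Y_1)\subset\mathbb{E}^{1/q}$. We replace $Y$ by a generically \'etale smooth alteration of the normalisation of $Y_1$ in $\mathbb{E}^{1/q}$. Then $k(Y)^q$ is a finite separable extension of $k(X)$, so $g$ is generically a Frobenius morphism followed by a finite \'etale one. Hence for general $x\in X(\kb)$, the fibre $g^{-1}(x)$ is defined near each of its points by the $q$-th powers of a regular system of parameters.

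Let $F'\subset g^*M$ be the sub-object with fibres $g^*F$. As $Y$ is connected, it suffices to find a sub-object of $M$ whose fibre at one point $x$ is $F_x$. The map $g$ is finite and flat away from a closed subset of $X$ of codimension at least $2$. By Lemma \ref{lemma: purity} and (I3), we may therefore assume that $X$ is affine and that $g$ is finite and flat. Lift $g$ to a finite flat map $\fr{Y}\to\fr{X}$ of smooth formal schemes. Let $\ca{M}$ and $\ca{F}'$ be the realisations of $M$ and $F'$, and put
\[ \ca{F}=\ker\big(\ca{M}\to g_*(g^*\ca{M}/\ca{F}')\big). \]
This is a saturated coherent subsheaf of $\ca{M}$, and its formation commutes with flat base change.

Take a general point $x$, and a standard polydisc $D$ at $x$, over a field $k'$ over which all points of $g^{-1}(x)$ are rational. The inverse image of $D$ in $\fr{Y}_{K'}$ is the locus where all functions in the ideal of $g^{-1}(x)$ have absolute value at most $|p|$. It is therefore a disjoint union of polydiscs $D_y$ of radius $|p|^{1/q}$, centred at $\ca{V}'$-points lifting the points $y$ of $g^{-1}(x)$. On $D_y$, the sub-connection $\ca{F}'$ of the trivial connection $x^*M\otimes\ca{O}$ is constant. Its value at the centre is $F'_y=F_x$, which is independent of $y$. Hence $\ca{F}|_D$ is the constant sub-connection with value $F_x$. Since $\fr{X}_K$ is connected and $\ca{M}/\ca{F}$ is torsion-free, $\ca{F}$ is stable under the connection everywhere. It defines the required sub-object.
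\end{proof}

\section{Sub-connections generated along a section}\label{sec: analytic}

Our only input from characteristic $0$ is the following. It says that the sub-connection generated along a section can be computed over an arbitrarily small open subset of the base.

Let $V=\Sp A$ be a smooth connected affinoid over $K$. Let $W$ be a flat projective $A$-scheme whose generic fibre is a smooth, geometrically connected curve. We write $W^\circ\subset W$ for the locus where $W$ is smooth over $A$, and fix a section $\sigma\in W^\circ(A)$.

\begin{proposition}\label{prop: analytic}
Let $\ca{M}$ be a connection on $W^\an$, and $\ca{L}\subset\sigma^*\ca{M}$ a sub-connection. Then there is a sub-connection $\ca{P}$ of $\ca{M}$ over $W^{\circ,\an}$ with the following properties.
\begin{enumerate}
\item We have $\ca{L}\subset\sigma^*\ca{P}$.
\item Let $D=\Sp A'\to V$ be a morphism such that $A'$ is a domain and $A\to A'$ is injective. If $\ca{N}\subset\ca{M}_D$ is a sub-connection on $W_D^\an$ with $\ca{L}_D\subset\sigma^*\ca{N}$, then $\ca{P}_D\subset\ca{N}$ over $W_D^{\circ,\an}$.
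\end{enumerate}
\end{proposition}

\begin{proof}
By relative GAGA \cite[Example 3.2.6]{Con06}, the bundles $\ca{M}$ and $\ca{N}$ are algebraic. So are their connections, which are splittings of coherent sheaves of first order principal parts.

Let $\F=\Frac A$, and let $\mathbb{K}$ be the function field of the integral scheme $W$. A uniformiser $t$ at the point $\sigma$ of $W_\F$ gives an embedding $\mathbb{K}\subset\F((t))$. Each continuous $K$-derivation $\partial$ of $A$ extends uniquely to $\mathbb{K}$ with $\partial t=0$, and this extension is induced by the coefficientwise action on $\F((t))$. These derivations commute with $\partial_t$, and together with $\partial_t$ they span the tangent sheaf at the generic point of $W$.

Put $\widehat{\ca{M}}=\ca{M}\otimes\F[[t]]$. In characteristic $0$, reduction modulo $t$ gives an isomorphism
\[ \ker\big(\nabla_{\partial_t}:\widehat{\ca{M}}\to\widehat{\ca{M}}\big)\cong\sigma^*\ca{M}\otimes_A\F. \]
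Let $\Lambda$ be the $\F$-subspace of the left hand side corresponding to $\ca{L}\otimes_A\F$. By integrability $\nabla_\partial$ preserves the left hand side, and on the right hand side it acts by the connection of $\sigma^*\ca{M}$. Hence it preserves $\Lambda$. By the Leibniz rule, the $\mathbb{K}$-vector space
\[ J=\ker\big(\ca{M}^\vee\otimes\mathbb{K}\to\mathrm{Hom}_\F(\Lambda,\F((t)))\big) \]
is stable under $\nabla_{\partial_t}$ and all the $\nabla_\partial$.

Let $\ca{P}\subset\ca{M}$ be the saturated subsheaf with generic stalk $J^\perp$. Over $W^\circ$ it is stable under the connection, and so it is a sub-connection there. As $\Lambda\subset J^\perp\otimes_{\mathbb{K}}\F((t))$, we have $\Lambda\subset\ca{P}\otimes\F[[t]]$. This gives (1).

For (2), let $\F'$, $\mathbb{K}'$, $\Lambda'=\Lambda\otimes_\F\F'$ and $J'$ be the corresponding objects over $A'$. The map $\F((t))\otimes_\F\F'\to\F'((t))$ is injective, and $\mathbb{K}'$ is the fraction field of $\mathbb{K}\otimes_\F\F'$. Therefore $J'=J\otimes_{\mathbb{K}}\mathbb{K}'$. Since $\ca{N}$ is stable under $\nabla_{\partial_t}$, a formal solution with initial value in $\sigma^*\ca{N}$ lies in $\ca{N}\otimes\F'[[t]]$. In particular $\Lambda'$ lies there, so the generic stalk of $\ca{N}^\perp$ is contained in $J'$. Thus $\ca{P}_D\to\ca{M}_D/\ca{N}$ vanishes at the generic point of the integral scheme $W_{A'}$. It vanishes everywhere, as its target is locally free.
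\end{proof}

\section{Transport along families of curves}\label{sec: transport}

Let $f:X\to S$ be proper with geometrically connected fibres, and let $M\in\I(X)$. Given $x\in X(\kb)$ with image $s$, and a subspace $L\subset M_x$, we write $\gen{L}$ for the smallest sub-object of $M|_{X_s}$ whose fibre at $x$ contains $L$. We call it the sub-object \emph{generated} by $L$. Its fibre at $x'\in X_s(\kb)$ is denoted $\gen{L}_{x'}$.

The aim of this section is to find actual sub-objects inside these fibres. We begin by joining two sections by a family of curves.

\begin{lemma}\label{lemma: curves}
Let $X\to B$ be a proper morphism to an integral variety. Let $a,a'$ be two distinct sections which meet a common irreducible component of the geometric generic fibre. After replacing $B$ by an alteration, there exist:
\begin{enumerate}
\item a smooth projective variety $\bar B$ in which $B$ is the complement of a divisor;
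\item a flat projective family of nodal curves $\bar C\to\bar B$, with smooth and geometrically connected generic fibre, and two sections $\sigma,\sigma'$ through its smooth locus;
\item a $B$-morphism $h:C=\bar C|_B\to X$ such that $h\sigma=a$ and $h\sigma'=a'$ over $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two points of an irreducible variety over an algebraically closed field lie on an irreducible curve \cite[\S6]{Mum70}. After a finite extension of $k(B)$, we thus have a smooth, projective, geometrically connected curve mapping to the generic fibre of $X$, with two rational points mapping to $a$ and $a'$. Extend $X\to B$ to a morphism $\bar X\to\bar B$ of proper varieties with $\bar X|_B=X$, and choose a projective model of the curve over $\bar B$ which maps to $\bar X$. After a modification of $\bar B$, we may assume that this model and the closure of the two points are flat over $\bar B$.

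We now apply the semi-stable modification theorem, due to de Jong, in the form \cite[Theorems 1.1 and 1.5]{Tem10}. After an alteration of $\bar B$, it gives a projective modification of our model, with the same generic fibre, which is a family of nodal curves, and in which the closure of the two points is \'etale over $\bar B$ and contained in the smooth locus. One more alteration achieves (1), and then this closure is the union of two sections.
\end{proof}

\begin{proposition}\label{prop: transport}
Let $f:X\to B$ be proper with geometrically connected fibres and integral base, and let $a,a'$ be sections of $f$. Let $M\in\I(X)$, and let $L\subset a^*M$ be a sub-object. After replacing $B$ by a smooth alteration, there is a sub-object $Q\subset a'^*M$ such that
\[ \rk Q\geq\rk L\qquad\text{and}\qquad Q_b\subset\gen{L_b}_{a'(b)}\ \text{ for every }b\in B(\kb). \]
\end{proposition}

\begin{proof}
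The geometric generic fibre is connected and $f$ is proper. So after an alteration there are sections $a=a_0,\dots,a_m=a'$, with $m\geq0$, such that any two consecutive ones are as in Lemma \ref{lemma: curves}. The conclusion of the proposition is transitive along such a chain, and is trivial if $m=0$. We may therefore assume that we have the data of Lemma \ref{lemma: curves}. If $\star\neq\dagger$, we replace $\bar B$ by $B$ and $\bar C$ by $C$.

Cover $\bar B$ by connected affine opens $\bar B_i$ on which the boundary divisor is principal. Put $B_i=B\cap\bar B_i$, and choose a smooth lift $\fr{B}_i=\Spf A_i$ of $\bar B_i$. A projective family of nodal curves over an affine base has unobstructed deformations (see \cite[\S1]{DM69}), and so does an ample line bundle on it. By Grothendieck's algebraisation theorem, $\bar C|_{\bar B_i}$ lifts to a flat projective $A_i$-scheme $\ca{C}$. Its generic fibre is smooth and geometrically connected, because the same is true of some fibre in characteristic $p$. The sections $\sigma,\sigma'$ lift to the smooth locus of $\ca{C}$, and we keep the same names for the lifts.

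Let $V=\Sp A$ be a connected affinoid strict neighbourhood of $]B_i[$ in $\fr{B}_{i,K}$, and put $W=\ca{C}\otimes_{A_i}A$. As $V$ shrinks, the spaces $W^\an$ are cofinal among the strict neighbourhoods of the tube of $C|_{B_i}$ in $\widehat{\ca{C}}_K$. So for $V$ small enough, $M$ is realised through $h$ by a connection $\ca{M}$ on $W^\an$, and $L$ by a sub-connection $\ca{L}\subset\sigma^*\ca{M}$. Let $\ca{P}$ be given by Proposition \ref{prop: analytic}. By (I3), $\sigma'^*\ca{P}$ defines a sub-object $Q_i$ of $a'^*M$ on the pair $(B_i,\bar B_i)$, and $\rk Q_i=\rk\ca{P}\geq\rk L$.

\begin{claimu}
Let $b\in B_i(\kb)$. Let $N$ be a sub-object either of $M|_{X_b}$ or, if $C_b$ is smooth, of $h^*M|_{C_b}$. Write $N_\sigma$ and $N_{\sigma'}$ for its fibres at (the images of) $\sigma(b)$ and $\sigma'(b)$. If $L_b\subset N_\sigma$, then $Q_{i,b}\subset N_{\sigma'}$.
\end{claimu}

Indeed, let $\fr{D}\to\fr{B}_i$ be a standard polydisc at $b$, over a field of definition of $N$. The special fibre of $\widehat{\ca{C}}\times_{\fr{B}_i}\fr{D}$ maps to $C_b$. Hence $N$ is realised by a sub-connection $\ca{N}\subset\ca{M}_D$ on $W_D^\an$. The four connections $\ca{L}_D$, $\sigma^*\ca{N}$, $\sigma'^*\ca{P}_D$ and $\sigma'^*\ca{N}$ on $D$ are constant, with values $L_b$, $N_\sigma$, $Q_{i,b}$ and $N_{\sigma'}$ respectively. The map $A\to\ca{O}(D)$ is flat, hence injective, and so the claim follows from Proposition \ref{prop: analytic}(2).

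The first case of the claim shows that $Q_{i,b}\subset\gen{L_b}_{a'(b)}$, and it remains to glue the $Q_i$. Suppose that $C_b$ is smooth, and let $\tilde b$ be a $\ca{V}'$-point lifting $b$. Then $\ca{C}_{\tilde b}$ is a smooth proper lift of $C_b$, and its generic fibre lies in $W^\circ$. By (I3), the restriction of $\ca{P}$ to this generic fibre realises a sub-object $N\subset h^*M|_{C_b}$, and we have $L_b\subset N_\sigma$ and $N_{\sigma'}=Q_{i,b}$. Together with the second case of the claim, this shows that $Q_{i,b}$ is the fibre at $\sigma'(b)$ of the sub-object of $h^*M|_{C_b}$ generated by $L_b$. This description does not involve $i$. Every overlap $B_i\cap B_j$ is connected and contains such a point $b$, so the $Q_i$ glue.
\end{proof}

\section{Isocrystals trivial on fibres and an exactness criterion}\label{sec: criterion}

In this section $f:X\to S$ is any proper morphism with geometrically connected fibres, subject to our standing assumptions if $\star=\crys$.

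\begin{theorem}\label{theo: trivial}
\begin{enumerate}
\item For $F\in\I(S)$, every sub-object of $f^*F$ is the pull-back of a sub-object of $F$. If $S$ is connected and $x\in X(k)$, then $\pi_1^\star(X,x)\to\pi_1^\star(S,f(x))$ is surjective.
\item An object $E\in\I(X)$ is a pull-back from $S$ if and only if $E|_{X_s}$ is trivial for every $s\in S(\kb)$.
\end{enumerate}
\end{theorem}

\begin{proof}
A sub-object of $f^*F$ is constant on each geometric fibre. Its fibres therefore form the pull-back of a family of subspaces of $F$, and this family is effective by Proposition \ref{prop: descent}. Surjectivity follows, since by Chevalley's theorem a proper closed subgroup of an affine group scheme stabilises a line, in some representation, which is not stable under the whole group.

In (2) the condition is clearly necessary, so suppose that it holds. If $\star=\crys$, then $f_{\crys*}E$ is an isocrystal whose formation commutes with base change to closed points \cite[Theorems I and II]{DTZ}. The counit $f^*f_{\crys*}E\to E$ is then an isomorphism on each fibre, hence an isomorphism.

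Suppose that $\star=\dagger$ or $\conv$. For two points $x,x'$ of a geometric fibre, triviality of $E$ on that fibre gives a canonical isomorphism $E_x\to E_{x'}$. The graphs of these isomorphisms form a family of subspaces $\Theta$ of $p_1^*E\oplus p_2^*E$ on $X\times_SX$. Let $B$ be an irreducible component of $X\times_SX$, with its reduced structure. The projections $p_1,p_2$ give two sections $a,a'$ of $X_B\to B$. Let $M\in\I(X_B)$ be the direct sum of the pull-backs of $p_1^*E|_B$ and of $E$, and let
\[ L\subset a^*M=p_1^*E|_B\oplus p_1^*E|_B \]
be the diagonal. Then $\gen{L_b}_{a'(b)}=\Theta_b$, which has dimension $\rk L$. By Proposition \ref{prop: transport}, $\Theta$ becomes effective on an alteration of $B$. This holds for every $B$, so $\Theta$ is effective by Proposition \ref{prop: descent}. It is thus the graph of an isomorphism $p_1^*E\to p_2^*E$. The cocycle condition can be checked at points, where it is clear, and so $E$ descends by (I4).
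\end{proof}

For $E\in\I(X)$ and $x\in X(\kb)$ with image $s$, let $R_x(E)\subset\End(E_x)$ be the linear span of the monodromy group of $E|_{X_s}$ at $x$. Equivalently, $R_x(E)$ is the fibre at $x$ of the sub-object of $\ca{H}om(E_x\otimes\one,E|_{X_s})$ generated by the identity. The $R_x(E)$ form a family of subspaces $R(E)$ of $\ca{E}nd(E)$. It depends only on the restrictions of $E$ to geometric fibres, so its formation commutes with base change on $S$.

\begin{proposition}\label{prop: criterion}
Suppose that $S$ is connected, and that $R(E)$ is effective for every $E\in\I(X)$. Then the homotopy sequence is exact at every $x\in X(k)$.
\end{proposition}

\begin{proof}
Let $s=f(x)$ and $G=\pi_1^\star(X,x)$, and let $H\subset G$ be the image of $\pi_1^\star(X_s,x)$. For $E\in\I(X)$, let $R\subset\End(x^*E)$ be the linear span of $H$. Then $R_x(E)=R\otimes_KK^\nr$. Indeed, the sub-object generated by the identity on the geometric fibre is defined over a finite Galois extension of $k$. It is Galois invariant by minimality, and so descends to $k$ by Proposition \ref{prop: descent}.

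Effectivity of $R(E)$ therefore implies that $R$ is stable under conjugation by $G$. Now a linear form on $\End(x^*E)$ kills $R$ if and only if the corresponding matrix coefficient vanishes on $H$, and every function on $G$ is a matrix coefficient of some $E$. Hence the ideal of $H$ is stable under conjugation, and $H$ is normal.

Suppose next that $H$ acts trivially on $x^*E$. Then $R_x(E\oplus\one)$ has dimension $1$. Since $X$ is connected, effectivity shows that $R_{x'}(E\oplus\one)$ has dimension $1$ for every $x'\in X(\kb)$. So on every geometric fibre the monodromy of $E\oplus\one$ acts by scalars, and therefore trivially. By Theorem \ref{theo: trivial}(2), $E$ comes from $S$. Thus the kernel of $G\to\pi_1^\star(S,s)$ acts trivially on every representation of $G/H$, and so is contained in $H$. The opposite inclusion is clear, and surjectivity is Theorem \ref{theo: trivial}(1).
\end{proof}

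\section{Generated sub-objects in families and exactness of the homotopy sequence}\label{sec: gen}

The geometric hypothesis that we really use is the following; the terminology is borrowed from \cite{Tem10}.

\begin{definition}
Let $S$ be an integral variety with generic point $\eta$. A morphism $f:X\to S$ is \emph{$\eta$-normal} if $\ca{O}_X\to\ca{O}_X\otimes_{\ca{O}_S}k(S)$ is injective and its image is integrally closed in the target.
\end{definition}

In this case every irreducible component of $X$ dominates $S$. Integral closure commutes with \'etale base change, so the condition passes to the strict henselisation $\ca{O}^{\mathrm{sh}}_{X,x}$ at any $x\in X(\kb)$. Since idempotents are integral, it follows that
\begin{equation}\label{eq: connected}
\Spec(\ca{O}^{\mathrm{sh}}_{X,x})\times_S\eta\ \text{ is connected.}
\end{equation}
A dominant morphism from a connected normal variety is $\eta$-normal. The other source of examples is the following well-known fact.

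\begin{lemma}\label{lemma: reduced}
A flat morphism with reduced fibres over a connected normal variety is $\eta$-normal.
\end{lemma}

\begin{proof}
Locally the morphism is given by $A\to A'$. Put $\F=\Frac A$. As $A$ is normal, the sequence $0\to A\to\F\to\bigoplus_{\fr{p}}\F/A_{\fr{p}}$ is exact, where $\fr{p}$ runs over the primes of height one. By flatness, $A'$ is the intersection of the $A'\otimes_AA_{\fr{p}}$ inside $A'\otimes_A\F$. We may thus assume that $A$ is a discrete valuation ring, with uniformiser $t$. If $u\in A'$ and $u/t^n$ is integral over $A'$ for some $n\geq1$, then $u$ is nilpotent in the reduced ring $A'/tA'$. So $u\in tA'$, and we conclude by induction on $n$.
\end{proof}

\begin{theorem}\label{theo: gen}
Let $f:X\to S$ be proper and $\eta$-normal, with geometrically connected fibres and a section $\sigma$. Let $M\in\I(X)$, and let $L\subset\sigma^*M$ be a sub-object. Then the family of subspaces
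\[ P_x=\gen{L_{f(x)}}_x\subset M_x\qquad(x\in X(\kb)) \]
is effective.
\end{theorem}

\begin{proof}
By an \emph{approximation} we mean a triple $(B,a,Q)$, where $B$ is a smooth connected variety, $a:B\to X$ is a proper morphism such that $fa$ is surjective, and $Q\subset a^*M$ is a sub-object with $Q_b\subset P_{a(b)}$ for all $b\in B(\kb)$. Pulling back $L$ to a smooth alteration of $S$ gives an example. Let $r$ be the largest rank of $Q$ in any approximation, and call an approximation \emph{maximal} if it attains this rank. The sum of two approximations with the same $(B,a)$ is again one. Hence a maximal approximation contains every other approximation with the same $(B,a)$, and in particular it is determined by $(B,a)$.

We first cover $X$ by maximal approximations. Fix one of them, say $(B_0,a_0,Q_0)$, and let $Z$ be an irreducible component of $X$. Some irreducible component of $B_0\times_SZ$ surjects onto $Z$, and therefore onto $S$. Let $B$ be a smooth alteration of it. The maps $B\to B_0\to X$ and $a:B\to Z\subset X$ give two sections of $X_B\to B$. We apply Proposition \ref{prop: transport} to these sections and the pull-back of $Q_0$. After altering $B$, this gives a sub-object $Q\subset a^*M$ of rank at least $r$. Its fibres lie in those of $P$, because on each geometric fibre of $f$ the family $P$ is a sub-object containing the fibres of $Q_0$. So $(B,a,Q)$ is a maximal approximation with $a(B)=Z$.

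Taking the disjoint union over all $Z$, we obtain a proper surjection $g:Y\to X$ and a sub-object $Q\subset g^*M$, which is a maximal approximation on each connected component of $Y$. Let $y,y'\in Y(\kb)$ have the same image $x$. Then $Q_y=Q_{y'}$ in each of the following two cases.
\begin{enumerate}
\item[(a)] The point $(y,y')$ lies on an irreducible component of $Y\times_XY$ which dominates $S$. Indeed, on a smooth alteration of that component, the two pull-backs of $Q$ are maximal approximations with the same map to $X$.
\item[(b)] The points $y$ and $y'$ lie on the same connected component of $g^{-1}(x)$. Indeed, $M$ is trivial on any smooth connected variety mapping to $g^{-1}(x)$, so $Q$ is constant on it.
\end{enumerate}

We now show that $Q_y=Q_{y'}$ in general. Let $T=\Spec\ca{O}^{\mathrm{sh}}_{X,x}$ and $Y_T=Y\times_XT$. Since $Y_T$ is proper over the henselian local scheme $T$, its connected components correspond bijectively to those of $g^{-1}(x)$. By (b) we get a decomposition
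\[ Y_T=\coprod\nolimits_FY_F \]
into non-empty open and closed subschemes, where $F$ runs over the finitely many subspaces of $M_x$ that occur as $Q_y$. Each $Y_F$ is flat over $Y$, and every component of $Y$ dominates $S$, so each $Y_F$ has a point over $\eta$. The images of the $Y_F$ thus give a covering of $T\times_S\eta$ by non-empty closed subsets.

These subsets are disjoint. For suppose that $Y_F\times_TY_{F'}$ has a point over $\eta$. By properness this point specialises to a $\kb$-point $(y,y')$ of the closed fibre. Then $(y,y')$ satisfies (a), and so $F=Q_y=Q_{y'}=F'$. It now follows from \eqref{eq: connected} that only one $F$ occurs, as claimed.

By Proposition \ref{prop: descent}, $Q$ is the pull-back of a sub-object $Q^X\subset M$ of rank $r$, and $Q^X_x\subset P_x$ for all $x$. On a smooth alteration of $S$, the pull-back of $\sigma^*Q^X$ is a maximal approximation, so it contains the pull-back of $L$. Hence for every $s$ the sub-object $Q^X|_{X_s}$ contains $\gen{L_s}$. This gives $P_x\subset Q^X_x$, and so $P$ is the family of fibres of $Q^X$.
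\end{proof}

\begin{corollary}\label{cor: R}
For $f$ as in Theorem \ref{theo: gen}, the family $R(E)$ is effective for every $E\in\I(X)$.
\end{corollary}

\begin{proof}
By Theorem \ref{theo: gen}, the identity of $\sigma^*E$ generates sub-objects
\[ P\subset\ca{H}om(f^*\sigma^*E,E),\qquad P'\subset\ca{H}om(E,f^*\sigma^*E). \]
Let $x\in X(\kb)$ have image $s$. Consider the Tannakian category generated by $E|_{X_s}$, and let $\Omega$ be the set of tensor isomorphisms over $\bar K$ from its fibre functor at $\sigma(s)$ to its fibre functor at $x$. This is a torsor under the $\bar K$-points of the monodromy group. Over $\bar K$, the space $P_x$ is spanned by the maps $\gamma_E:E_{\sigma(s)}\to E_x$ for $\gamma\in\Omega$, and $P'_x$ by their inverses. The space $R_x(E)$ is spanned by the $\gamma_E\circ\delta_E^{-1}$ for $\gamma,\delta\in\Omega$. Hence $R(E)$ is the family of fibres of the image of the composition map $P\otimes P'\to\ca{E}nd(E)$.
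\end{proof}

\begin{proof}[Proof of Theorems \ref{theo: main} and \ref{theo: crys}]
Choose a proper surjection $S'\to X$ with $S'$ smooth. For each connected component $B$ of $S'$, the morphism $X_B\to B$ has a section, and it is $\eta$-normal by Lemma \ref{lemma: reduced}. By Corollary \ref{cor: R}, for any $E\in\I(X)$ the family $R(E)$ becomes effective on $X_{S'}$. Since $X_{S'}\to X$ is proper and surjective, $R(E)$ is effective by Proposition \ref{prop: descent}. We conclude by Proposition \ref{prop: criterion}.
\end{proof}

The same argument covers some morphisms which are not flat, or have non-reduced fibres.

\begin{corollary}\label{cor: normal}
Let $\star=\dagger$ or $\conv$. Let $f:X\to S$ be a proper morphism of connected normal varieties with geometrically connected fibres. Suppose that $f$ has sections \'etale locally on $S$, for example that it is smooth at some point of each fibre. Then the homotopy sequence is exact at every $x\in X(k)$.
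\end{corollary}

\begin{proof}
Repeat the previous proof, taking for $S'\to S$ an \'etale surjection over which $f$ has a section. Each $X_B$ is connected and normal, hence $\eta$-normal over $B$.
\end{proof}

\section{Comparison with the \'etale homotopy sequence}\label{sec: etale}

In this section $k$ is algebraically closed, $\star$ is $\dagger$ or $\conv$, and $f:X\to S$ is a proper morphism with connected fibres and connected base. Recall from \cite[IX.6.11]{SGA1} that $\pi_1^\et(X)\to\pi_1^\et(S)$ is surjective, and that a finite \'etale cover of $X$ comes from $S$ if it splits on every geometric fibre. By proper base change it suffices to check this on closed fibres. One implication between the two kinds of exactness needs no further hypothesis.

\begin{proposition}\label{prop: toetale}
If the homotopy sequence for $\pi_1^\star$ is exact at $x\in X(k)$, then so is the \'etale homotopy sequence.
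\end{proposition}

\begin{proof}
Let $\Gamma$ be a finite group. By (I4), a pointed $\Gamma$-torsor on a connected variety $Y$ turns representations of $\Gamma$ into isocrystals, and so defines a homomorphism $\pi_1^\star(Y)\to\Gamma$. This has the same image as $\pi_1^\et(Y)\to\Gamma$. Indeed, after reducing the structure group the torsor is connected. The isocrystal attached to the regular representation then has a one-dimensional space of global sections, so $\pi_1^\star(Y)\to\Gamma$ is onto.

Now let $Z\to X$ be a connected Galois cover with group $\Gamma$. Put $s=f(x)$, and let $H\subset\Gamma$ be the image of $\pi_1^\et(X_s,x)$. It is also the image of $\pi_1^\star(X_s,x)$, and so it is normal. The isocrystal attached to $K[\Gamma/H]$ is trivial on $X_s$. By exactness it comes from $S$, and is therefore trivial on every closed fibre. Thus $Z/H$ splits on every closed fibre, and comes from $S$. This shows that the kernel of $\pi_1^\et(X,x)\to\pi_1^\et(S,s)$ maps into $H$, for every $Z$, as required.
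\end{proof}

\begin{example}\label{exa: multiple}
Let $\ell\neq p$ be a prime. Let $\mathbb{Z}/\ell$ act on an elliptic curve $C$ by translation by a point of order $\ell$, and on $\mathbb{A}^1$ through $\mu_\ell$. Put $X=(C\times\mathbb{A}^1)/(\mathbb{Z}/\ell)$. Then $X\to\mathbb{A}^1/\mu_\ell$ is a flat projective morphism of smooth varieties with connected fibres, one of which is not reduced. The \'etale cover $C\times\mathbb{A}^1\to X$ splits on all fibres except that one. By Proposition \ref{prop: toetale}, the sequence for $\pi_1^\star$ is not exact at any point of a reduced fibre.
\end{example}

For normal varieties, obstructions of this kind are locally the only ones. The use of fixed points at the end of the next proof is close to an argument of Langer and Zhang \cite[Proposition 2.1]{LZb}.

\begin{theorem}\label{theo: etale}
Suppose that $X$ and $S$ are normal, and that every closed fibre of $f$ has an irreducible component of dimension $d=\dim X-\dim S$. The following are equivalent.
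\begin{enumerate}
\item For every connected \'etale $S$-variety $U$, the \'etale homotopy sequence of $X_U\to U$ is exact at every point of $X_U(k)$.
\item For every connected \'etale $S$-variety $U$, the homotopy sequence of $X_U\to U$ for $\pi_1^\star$ is exact at every point of $X_U(k)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{prop: toetale}, (2) implies (1). Assume (1). All our hypotheses are stable under connected \'etale base change, so by Proposition \ref{prop: criterion} it suffices to show that $R(E)$ is effective for $E\in\I(X)$. By Proposition \ref{prop: descent} we may work \'etale locally around a given point $s_0\in S(k)$.

Choose a closed point of $X_{s_0}$ lying on a component of dimension $d$ and on no other, and $d$ functions near it in $X$ whose common zero locus meets $X_{s_0}$ in this point alone. An irreducible component of the zero locus through the point has dimension at least $\dim S$, and is quasi-finite over $S$ at the point. After an \'etale localisation \cite[18.12.1]{EGA4}, we thus have an integral variety $T$, finite and surjective over $S$, with an $S$-morphism $T\to X$. Let $S'$ be the normalisation of $S$ in a finite normal extension of $k(S)$ containing $k(T)$, and let $\Gamma=\mathrm{Aut}(S'/S)$. Then $X_{S'}\to S'$ has a section.

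The generic fibre of $f$ is normal and geometrically connected, hence geometrically irreducible. Let $Y$ be the relative normalisation of $X_{S'}$ in its reduced generic fibre over $S'$. Then $Y$ is integral, finite over $X_{S'}$, and $\eta$-normal over $S'$. Since $S'$ is normal, the section lifts to $Y$, and the fibres of $Y\to S'$ are geometrically connected by Zariski's connectedness theorem. The group $\Gamma$ acts on $Y$, and $k(Y)/k(X)$ is a normal extension with automorphism group $\Gamma$. As $X$ is normal, $\Gamma$ acts transitively on the fibres over $X(k)$ of the normalisation of $Y$, and hence on the fibres of $Y(k)\to X(k)$. In particular $Y_{s'}\to X_s$ is surjective whenever $s'\in S'(k)$ lies over $s\in S(k)$.

\begin{claimu}
For such $s'$ and $s$, and any $M\in\I(X_s)$, every sub-object of $M|_{Y_{s'}}$ is the pull-back of a sub-object of $M$.
\end{claimu}

Granting this, generated sub-objects on $X_s$ pull back to generated sub-objects on $Y_{s'}$. So the family $R(E|_Y)$ formed for $Y\to S'$ is the pull-back of $R(E)$. The former is effective by Corollary \ref{cor: R}, and hence so is the latter, by Proposition \ref{prop: descent}.

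To prove the claim, pass to an \'etale neighbourhood of $s$ over which the points of $S'$ above $s$ lie on distinct connected components. Replace $S'$ by the component through $s'$, $Y$ by the part lying over it, and $\Gamma$ by the stabiliser of $s'$. The action of $\Gamma$ is still generically free on $S'$, and transitive on the fibres of $Y(k)\to X(k)$. Let $\Gamma_0\subset\Gamma$ be the normal subgroup generated by the elements having a fixed point in $Y_{s'}(k)$. We first show that $\Gamma_0=\Gamma$.

Fixed loci in $Y$ are proper over $S$. So after shrinking $S$ around $s$, no element of $\Gamma\setminus\Gamma_0$ has a fixed point in $Y$. Then $\Gamma/\Gamma_0$ acts freely on $Y/\Gamma_0$, and $Y/\Gamma_0\to Y/\Gamma$ is a finite \'etale Galois cover. The map $Y/\Gamma\to X$ is finite and bijective on $k$-points, hence a universal homeomorphism. Our cover therefore comes from a Galois cover $Z\to X$ with group $\Gamma/\Gamma_0$. For general $s_1\in S(k)$, the fibre of $Y/\Gamma_0$ over $s_1$ surjects onto that of $S'/\Gamma_0$, which has $[\Gamma:\Gamma_0]$ points. So $Z$ splits over $X_{s_1}$. By (1) it comes from $S$, and thus also splits over $X_s$. But $Z_s$ is connected, being the image of $Y_{s'}$. Hence $\Gamma_0=\Gamma$.

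Finally let $N\subset M|_{Y_{s'}}$ be a sub-object. If $\gamma\in\Gamma$ fixes a point of $Y_{s'}(k)$, then $N$ and $\gamma^*N$ have the same fibre at that point. They are equal, since $Y_{s'}$ is connected. Such elements generate $\Gamma$, so $N$ is invariant under $\Gamma$. By transitivity, the fibre $N_y$ depends only on the image of $y$ in $X_s$, and $N$ descends by Proposition \ref{prop: descent}.
\end{proof}

\begin{remark}\label{rem: dJ}
Let $Z$ be a smooth, connected, projective variety of positive dimension with $\pi_1^\et(Z)=1$. Let $X$ be the total space of the dual of an ample line bundle on $Z$, and $f:X\to S$ the contraction of the zero section to the vertex of the normal affine cone. The fibres of $f$ are simply connected, so condition (1) of Theorem \ref{theo: etale} holds. The only hypothesis that fails is the one on dimensions. Condition (2), at a point outside the zero section, would say that every isocrystal on $X$ comes from $S$. Pulling back along $X\to Z$ and restricting to the zero section, we would find that every convergent isocrystal on $Z$ is trivial. This is de Jong's conjecture for convergent isocrystals, see \cite{ES18}, and our method does not address it.
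\end{remark}

\section{Applications}\label{sec: app}

We end with three consequences. The first says that monodromy does not jump in a family, even at singular fibres.

\begin{corollary}
Suppose that $k$ is algebraically closed, and let $f$ be as in Theorem \ref{theo: main} or Theorem \ref{theo: crys}. If $E\in\I(X)$ has rank $n$, then the conjugacy class in $\mathrm{GL}_{n,\bar K}$ of the monodromy group of $E|_{X_s}$ is independent of $s\in S(k)$. In particular, if $E$ is absolutely irreducible on one closed fibre, then it is so on all of them.
\end{corollary}

\begin{proof}
By exactness, the monodromy group at $x\in X_s(k)$ is the subgroup of the monodromy group of $E$ that acts trivially on all those objects of the Tannakian category generated by $E$ which come from $S$. Any two fibre functors of this category become isomorphic over $\bar K$, and such an isomorphism respects these subgroups.
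\end{proof}

The other two extend the K\"unneth and Lefschetz theorems of \cite{LP} beyond the smooth projective case. In both, $\star=\dagger$ or $\conv$.

\begin{corollary}
Let $X$ and $Y$ be connected varieties with rational points $x$ and $y$, and suppose that $Y$ is proper. Then
\[ \pi_1^\star(X\times Y,(x,y))\to\pi_1^\star(X,x)\times\pi_1^\star(Y,y) \]
is an isomorphism.
\end{corollary}

\begin{proof}
Nilpotent thickenings do not change our categories, so we may assume that $Y$ is reduced, hence geometrically reduced. Theorem \ref{theo: main} then applies to $X\times Y\to X$. Projection to $Y$ gives a retraction of the first map of the homotopy sequence, and the result follows.
\end{proof}

\begin{corollary}
Suppose that $k$ is algebraically closed. Let $X\subset\mathbb{P}^n_k$ be a connected normal projective variety of dimension at least $2$. Let $Y=X\cap H$ be a hyperplane section which is smooth at some point $y\in Y(k)$. Then $\pi_1^\star(Y,y)\to\pi_1^\star(X,y)$ is surjective.
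\end{corollary}

\begin{proof}
We may assume that $X\not\subset H$, so that $X$ is smooth at $y$. Choose a hyperplane $H'$ through $y$ which is transverse to $Y$ at $y$. Let $\widetilde X$ be the normalisation of the graph of the rational map $X\dashrightarrow\mathbb{P}^1$ defined by the pencil spanned by $H$ and $H'$. The fibre of $\widetilde X\to X$ over $y$ is a section of $\widetilde X\to\mathbb{P}^1$. As $\widetilde X$ is irreducible, the Stein factorisation shows that $\widetilde X\to\mathbb{P}^1$ has connected fibres. Let $\widetilde Y$ be the fibre corresponding to $H$, with its point above $y$ as base point.

We have $\pi_1^\star(\mathbb{P}^1_k)=1$, by (I3) and the triviality of connections on $\mathbb{P}^1_K$. So $\pi_1^\star(\widetilde Y)\to\pi_1^\star(\widetilde X)$ is surjective by Corollary \ref{cor: normal}. The map $\widetilde X\to X$ has connected fibres by Zariski's main theorem, so $\pi_1^\star(\widetilde X)\to\pi_1^\star(X)$ is surjective by Theorem \ref{theo: trivial}(1). The composite factors through $\pi_1^\star(Y,y)$.
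\end{proof}

\end{document}
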